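\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{MainTheorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\zr}{zr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Zonoids and the average distortion of normed spaces in $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest average distortion in $L_1$ of an $n$-dimensional normed space is of order $\sqrt n$. For the $\theta$-snowflake with $\theta>\frac12$, the order is $n^{\theta-1/2}$. Hence the exponent $\frac12$ in Naor's average John theorem remains optimal when Hilbert space is replaced by $L_1$. We also bound the average distortion of an arbitrary space from below by the zonoid ratio of its dual, determine its order for the nuclear norm, and prove a polynomial lower bound for certain spaces with an unconditional basis.
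\end{abstract}

\maketitle

\section{Introduction and statement of main results}

By John's theorem \cite{john}, an $n$-dimensional normed space embeds into Hilbert space with distortion $\sqrt n$. For many purposes, such as finding sparse cuts or near neighbors, one needs much less than a bi-Lipschitz embedding: a Lipschitz map which preserves the average distance of a given point set is enough \cite{knt,llr,rabinovich}. One would like to know how much is gained by this relaxation.

For embeddings into Hilbert space, the answer is given by Naor's average John theorem \cite{naor21}, see also \cite{eskenazis}. If the distance $\|x-y\|$ is replaced by $\|x-y\|^{1/2}$, then the quadratic average distortion is $O(\sqrt{\log n})$. For any larger exponent it may be a power of $n$. The example showing this is the Hamming cube in $\ell_1^n$.

The target which corresponds to cuts is $L_1$, and here the Hamming cube is no obstruction. This leaves the question whether every $n$-dimensional normed space embeds into $L_1$ with average distortion $(\log n)^{O(1)}$, or at least $n^{o(1)}$, without any change of the metric. We give a negative answer and find the exact order of growth.

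\begin{Definition}[Average distortion] \label{def_av}
Let $X$ be a real normed space and $0<\theta\leq 1$. Then $\av_\theta(X)$ is the infimum of all $D$ such that for every finite set $S\subset X$ and every probability measure $\mu$ on $S$ there is a map $f:S\to L_1$ with
\begin{enumerate}
\item $\|f(x)-f(y)\|_1\leq D\|x-y\|^\theta$ for all $x,y\in S$,
\item $\iint\|f(x)-f(y)\|_1\,d\mu(x)d\mu(y)\geq\iint\|x-y\|^\theta\,d\mu(x)d\mu(y)$.
\end{enumerate}
We abbreviate $\av(X):=\av_1(X)$.
\end{Definition}

In \cite{naor21}, the map $f$ has to be defined on all of $X$ and all Borel probability measures are admitted. Our lower bounds hold a fortiori for that notion. The letters $c,C$ will stand for positive absolute constants.

Since Hilbert space is isometric to a subspace of $L_1$, we have $\av(X)\leq\sqrt n$ if $\dim X=n$. The spaces $\ell_p$ satisfy $\av(\ell_p)\leq Cp$ \cite{knt,naor14}, so that $\av(\ell_p^n)\leq C\log n$ for all $p$. Expanders show that $\av(\ell_\infty^n)\geq c\log n$ \cite{llr}. We are not aware of any earlier lower bound which grows faster than the logarithm of the dimension.

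\begin{MainTheorem} \label{mainthm_sharp}
For all $n$ and all $\frac12<\theta\leq 1$,
\begin{displaymath}
c\,n^{\theta-\frac12}\leq\sup_{\dim X=n}\av_\theta(X)\leq\frac{C}{\sqrt{2\theta-1}}\,n^{\theta-\frac12}.
\end{displaymath}
The lower bound is attained, for all $\theta$ at once, by a quotient of $\ell_1^k$ with $k\leq Cn$. In particular, the largest value of $\av(X)$ in dimension $n$ is of order $\sqrt n$.
\end{MainTheorem}

Thus John's bound cannot be improved, beyond a constant factor, even by passing to $L_1$ and to average distortion at the same time.

There is a dual formulation. Let $(a_{ij})$ be a stochastic matrix which is reversible with respect to a probability vector $(\pi_i)$. Its conductance is $h:=\min\pi(A)^{-1}\sum_{i\in A,j\notin A}\pi_ia_{ij}$, where $0<\pi(A)\leq\frac12$. Consider the inequality
\begin{equation} \label{eq_cheeger}
\sum_{i,j}\pi_i\pi_j\|x_i-x_j\|\leq K\sum_{i,j}\pi_ia_{ij}\|x_i-x_j\|,\quad x_i\in X.
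\end{equation}
For $X=\R$ it holds with $K=1/h$, and hence for $\dim X=n$ with $K=\sqrt n/h$. Naor's theorem and Cheeger's inequality give $K=C(\log n)/h^2$. An estimate of this type underlies the space partitions for general norms in \cite{annrw}. The square cannot be removed.

\begin{Corollary} \label{cor_conductance}
For each $n$ there are an $n$-dimensional normed space and a reversible stochastic matrix of conductance $h>0$ for which \eqref{eq_cheeger} requires $K\geq c\sqrt n/h$.
\end{Corollary}

Theorem \ref{mainthm_sharp} rests on an estimate which applies to every normed space. Let $B$ be the unit ball of $X$ and $B^\circ\subset X^*$ its polar body. The {\it zonoid ratio} of $X^*$ is
\begin{displaymath}
\zr(X^*):=\min\left\{\left(\frac{\vol B^\circ}{\vol Z}\right)^{\frac1n}: Z\subset B^\circ\text{ is a centered zonoid}\right\}.
\end{displaymath}

\begin{MainTheorem}[General lower bounds] \label{mainthm_zonoid}
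Let $X=(\R^n,\|\cdot\|)$ and let $G$ be a standard Gaussian vector in $\R^n$.
\begin{enumerate}
\item Let $\tau$ be a finite measure on the Euclidean unit sphere such that $\int|\langle\xi,v\rangle|\,d\tau(v)\geq|\xi|$ for all $\xi\in\R^n$. Then for $0<\theta\leq1$,
\begin{displaymath}
\av_\theta(X)\geq\frac{\theta}{8}\cdot\frac{\E\|G\|^\theta}{\int\|v\|^\theta\,d\tau(v)}.
\end{displaymath}
\item We have $\av(X)\geq c\zr(X^*)$.
\end{enumerate}
\end{MainTheorem}

\begin{Corollary} \label{cor_schatten}
Let $S_p^m$ be the space of real $m\times m$ matrices with the Schatten $p$-norm, where $1\leq p\leq2$. Then
\begin{displaymath}
c\,m^{\frac1p-\frac12}\leq\av(S_p^m)\leq m^{\frac1p-\frac12}.
\end{displaymath}
\end{Corollary}

For $\theta=1$, the quotient in Theorem \ref{mainthm_zonoid} (i) is a linear quantity, of the kind which defines the Gaussian average property of Casazza and Nielsen \cite{casazza_nielsen}. On subspaces of an $n$-dimensional space with a $1$-unconditional basis it is $O(\sqrt{\log n})$, see the remark at the end of Section \ref{sec_lattice}. Our third theorem shows that such spaces are subject to a different obstruction.

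\begin{MainTheorem} \label{mainthm_lattice}
For each $n$ there is an $n$-dimensional normed space $X$ with a $1$-unconditional basis such that $\av(X)\geq c\,n^{1/17}$.
\end{MainTheorem}

We do not know the optimal exponent in this theorem.

The earlier work closest in method is the recent construction \cite{openai} of $N$-point metrics of negative type whose average distortion in $L_1$ is $(\log N)^{1/2-o(1)}$. There, the gradients of the coordinates of a smoothed contraction are constrained in many directions, and a first-moment Poincar\'e inequality is summed over the coordinates. The proof of Theorem \ref{mainthm_zonoid} (i) follows the same scheme, with the semigroup argument of Ledoux \cite{ledoux}. The result of \cite{openai} is a bound in terms of the number of points, whereas we have to control the dimension of an ambient normed space.

\section{Notations and background}

We write $|\cdot|$ for the Euclidean norm and $B_2^n$ for its unit ball. Standard facts on convex bodies and on random vectors can be found in \cite{schneider} and \cite{vershynin}.

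If $S$ is finite and $f:S\to L_1$, then there are numbers $\lambda_A\geq0$ such that
\begin{equation} \label{eq_cuts}
\|f(x)-f(y)\|_1=\sum_{A\subset S}\lambda_A|\one_A(x)-\one_A(y)|,\quad x,y\in S,
\end{equation}
and every sum of this form comes from a map into $L_1$ \cite{deza_laurent}.

A {\it centered zonoid} is a convex body with support function $v\mapsto\int|\langle\xi,v\rangle|\,d\nu(\xi)$, where $\nu$ is a finite measure with compact support. Centered zonoids form a closed convex cone under Minkowski addition. We denote the mixed volume $V(K[n-1],L)$ by $V_1(K,L)$ and the orthogonal projection of $K$ onto $\xi^\perp$ by $K|\xi^\perp$.

\begin{Theorem}[Ball, \cite{ball_shadows}] \label{thm_ball}
Every convex body in $\R^n$ with non-empty interior has a linear image $K$ of volume $1$ such that $\vol_{n-1}(K|\xi^\perp)\geq1$ for all $\xi\neq0$.
\end{Theorem}

The next statement is the case $p=1$, $q=r=2$, $Y=\ell_2$ of \cite[Theorem 12]{naor21}, combined with John's theorem.

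\begin{Theorem}[Naor] \label{thm_naor}
Let $\dim X=n$, $\frac12<\theta\leq1$ and $D:=C(2\theta-1)^{-1/2}n^{\theta-1/2}$. For each finitely supported probability measure $\nu$ on $X$ there is a map $g:X\to\ell_2$ with $|g(x)-g(y)|\leq\|x-y\|^\theta$ and
\begin{displaymath}
\iint|g(x)-g(y)|^2\,d\nu(x)d\nu(y)\geq D^{-2}\iint\|x-y\|^{2\theta}\,d\nu(x)d\nu(y).
\end{displaymath}
\end{Theorem}

The Gaussian Poincar\'e inequality of Maurey and Pisier \cite{pisier} says that
\begin{equation} \label{eq_pisier}
\E|\varphi(G)-\E\varphi(G)|\leq\sqrt{\pi/2}\;\E|\nabla\varphi(G)|
\end{equation}
for Lipschitz functions $\varphi$. Burkholder's inequality \cite{burkholder} says that real martingale differences $d_i$ and constants $b_i\in[-1,1]$ satisfy
\begin{equation} \label{eq_burkholder}
\Big\|\sum_ib_id_i\Big\|_{L_q}\leq(q-1)\Big\|\sum_id_i\Big\|_{L_q},\quad 2\leq q<\infty.
\end{equation}

Finally, a ball can be approximated by a sum of proportionally many segments \cite{flm,kashin}. We need the following form of this fact.

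\begin{Lemma} \label{lemma_frame}
There is an integer $\kappa$ with the following property. For each $n$ and $k:=\kappa n$ there are vectors $v_1,\ldots,v_k\in\{\pm n^{-1/2}\}^n$, each occurring at least twice in the list, such that
\begin{equation} \label{eq_frame}
\sqrt n\,|\xi|\leq\sum_{j=1}^k|\langle\xi,v_j\rangle|\leq2\kappa\sqrt n\,|\xi|,\quad\xi\in\R^n.
\end{equation}
Equivalently, the linear map $Q:\R^k\to\R^n$ with $Qe_j=v_j$ satisfies
\begin{equation} \label{eq_zonotope}
\sqrt n\,B_2^n\subset Q[-1,1]^k\subset2\kappa\sqrt n\,B_2^n.
\end{equation}
\end{Lemma}

\proof
Choose the $v_j$ independently and uniformly. For a unit vector $\xi$, the variables $\sqrt n|\langle\xi,v_j\rangle|$ are uniformly subgaussian, and their mean lies in $[2^{-1/2},1]$ by Khintchine's inequality \cite{szarek}. Their average thus lies in $[0.6,1.1]$ with probability at least $1-2e^{-ck}$. If $\kappa\geq5$ is large enough, then with positive probability this holds on a $\frac14$-net of the sphere with at most $9^n$ points. The average is a seminorm in $\xi$, so it lies in $[\frac15,2]$ on the whole sphere. This gives \eqref{eq_frame}. Listing each vector twice doubles $\kappa$ and preserves \eqref{eq_frame}.
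\endproof

\section{Proof of Theorem \ref{mainthm_zonoid}}

Let $G,G'$ be independent standard Gaussian vectors. Put $\sigma_t:=\sqrt{1-e^{-2t}}$ and let $P_t\varphi(x):=\E\varphi(e^{-t}x+\sigma_tG)$ be the Ornstein--Uhlenbeck semigroup. Expectations and covariances of functions on $\R^n$ refer to the Gaussian measure. For bounded Borel functions $\varphi$ and $t>0$,
\begin{equation} \label{eq_derivative}
\partial_vP_t\varphi(x)=\frac{e^{-t}}{\sigma_t}\,\E\left[\langle G,v\rangle\,\varphi(e^{-t}x+\sigma_tG)\right].
\end{equation}

\begin{Lemma} \label{lemma_semigroup}
For each bounded Borel function $\varphi$ and each $s>0$,
\begin{displaymath}
\E|P_{2s}\varphi-\E\varphi|\leq2\int_s^\infty\frac{e^{-t}}{\sigma_t}\,\E|\nabla P_t\varphi|\,dt.
\end{displaymath}
\end{Lemma}

\proof
Let $\psi$ be the sign of $P_{2s}\varphi-\E\varphi$. The left hand side equals
\begin{displaymath}
\Cov(P_s\varphi,P_s\psi)=2\int_s^\infty\E\langle\nabla P_t\varphi,\nabla P_t\psi\rangle\,dt,
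\end{displaymath}
and $|\nabla P_t\psi|\leq e^{-t}/\sigma_t$ by \eqref{eq_derivative}.
\endproof

\proof[Proof of part (i)]
Let $D>\av_\theta(X)$ and $\delta>0$. The radial retraction of $X$ onto $\delta^{-1}B$ is $2$-Lipschitz. Composing it with a Borel rounding to a finite $\delta$-net $S$ of $\delta^{-1}B$, we get a map $R_\delta:X\to S$ such that $\|R_\delta x-R_\delta y\|\leq2\|x-y\|+2\delta$. Moreover, $R_\delta x\to x$ as $\delta\to0$.

Let $f$ be given by Definition \ref{def_av} for the law of $R_\delta G$, and put $\varphi_A:=\one_A\circ R_\delta$. By \eqref{eq_cuts},
\begin{equation} \label{eq_holder}
d(x,y):=\sum_A\lambda_A|\varphi_A(x)-\varphi_A(y)|\leq2D\left(\|x-y\|^\theta+\delta^\theta\right),
\end{equation}
and $\E d(G,G')\geq\E\|R_\delta G-R_\delta G'\|^\theta$.

Fix $x$, $t>0$ and $v$ with $|v|=1$. The variable $g:=\langle G,v\rangle$ is independent of $W:=e^{-t}x+\sigma_t(G-gv)$. Hence $\E[g\varphi_A(W)]=0$, and we may subtract this term in \eqref{eq_derivative}. Since $\E|g|\leq1$ and $\E|g|^{1+\theta}\leq1$, we obtain
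\begin{align*}
\sum_A\lambda_A|\partial_vP_t\varphi_A(x)| & \leq\frac{e^{-t}}{\sigma_t}\,\E\big[|g|\,d(W+\sigma_tgv,W)\big]\\
& \leq2D\,\frac{e^{-t}}{\sigma_t}\left(\sigma_t^\theta\|v\|^\theta+\delta^\theta\right).
\end{align*}
By the assumption on $\tau$, we have $|\nabla P_t\varphi_A|\leq\int|\partial_vP_t\varphi_A|\,d\tau(v)$. We insert this in Lemma \ref{lemma_semigroup} and substitute $\sigma=\sigma_t$, so that $e^{-2t}\sigma_t^{-2}dt=d\sigma/\sigma$. The result is
\begin{displaymath}
\sum_A\lambda_A\E|P_{2s}\varphi_A-\E\varphi_A|\leq4D\int_{\sigma_s}^1\int\left(\sigma^\theta\|v\|^\theta+\delta^\theta\right)d\tau(v)\,\frac{d\sigma}{\sigma}.
\end{displaymath}
Furthermore, \eqref{eq_holder} gives
\begin{displaymath}
\sum_A\lambda_A\E|\varphi_A-P_{2s}\varphi_A|\leq2D\left(\E\|(1-e^{-2s})G-\sigma_{2s}G'\|^\theta+\delta^\theta\right).
\end{displaymath}
Now $\E d(G,G')\leq2\sum_A\lambda_A\E|\varphi_A-\E\varphi_A|$ is at most twice the sum of these two bounds. We first let $\delta\to0$, using Fatou's lemma, and then $s\to0$. It follows that
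\begin{displaymath}
\E\|G\|^\theta\leq\E\|G-G'\|^\theta\leq\frac{8D}{\theta}\int\|v\|^\theta\,d\tau(v).
\end{displaymath}
\endproof

If $\theta=1$, the measure $\tau$ may be any compactly supported finite measure on $\R^n$: replace it by the push-forward of $|v|\,d\tau(v)$ under $v\mapsto v/|v|$.

For part (ii), we extract such a measure from a zonoid of maximal volume. This step is a version of the known duality between the zonoid ratio and $1$-summing norms \cite{ball_gl,gordon_junge}. Volume maximization over a convex family of zonoids in $B^\circ$ is also used in \cite{bernig}. We may assume that $n\geq2$.

\begin{Proposition} \label{prop_maximal}
Let $Z$ have maximal volume among the centered zonoids in $B^\circ$. Then there is a probability measure $\tau$ on $B$ such that
\begin{displaymath}
\int_B|\langle\xi,v\rangle|\,d\tau(v)\geq N(\xi):=\frac{2|\xi|}{n}\,\frac{\vol_{n-1}(Z|\xi^\perp)}{\vol Z},\quad\xi\neq0.
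\end{displaymath}
\end{Proposition}

\proof
Let $Z'\subset B^\circ$ be a centered zonoid. Then so is $(1-t)Z+tZ'$ for $0\leq t\leq1$. Differentiating its volume at $t=0$ yields $V_1(Z,Z')\leq\vol Z$.

Note that $N(\xi)=V_1(Z,[-\xi,\xi])/\vol Z$. Let $\nu$ be a probability measure on the compact set $\{N=1\}$ and put $M:=\max_{v\in B}\int|\langle\xi,v\rangle|\,d\nu(\xi)$. The zonoid $Z'$ generated by $\nu/M$ lies in $B^\circ$. By linearity of the mixed volume, $V_1(Z,Z')=M^{-1}\vol Z$. Hence $M\geq1$ for every $\nu$. The minimax theorem, applied to the continuous kernel $|\langle\xi,v\rangle|$ on $\{N=1\}\times B$, provides $\tau$.
\endproof

\proof[Proof of part (ii)]
Both sides are independent of the coordinates. By Theorem \ref{thm_ball}, we can choose coordinates on $X^*$, and dual coordinates on $X$, such that $\vol Z=1$ and $N(\xi)\geq2|\xi|/n$. Part (i), applied to $\frac n2\tau$, gives $\av(X)\geq\E\|G\|/(4n)$. The norm is the support function of $B^\circ$, so Urysohn's inequality implies
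\begin{displaymath}
\E\|G\|\geq\E|G|\left(\frac{\vol B^\circ}{\vol B_2^n}\right)^{\frac1n}\geq c\,n\,(\vol B^\circ)^{\frac1n}=c\,n\zr(X^*).
\end{displaymath}
\endproof

\section{Proof of Theorem \ref{mainthm_sharp}}

The extremal spaces are of the type introduced by Gluskin \cite{gluskin}.

\begin{Proposition}
Let $v_1,\ldots,v_k$ be as in Lemma \ref{lemma_frame} and let $X$ have the unit ball $B:=\conv\{\pm v_1,\ldots,\pm v_k\}$. Then $\av_\theta(X)\geq c\,n^{\theta-1/2}$ for $\frac12\leq\theta\leq1$.
\end{Proposition}

\proof
By Carath\'eodory's theorem, applied in the facets, $B$ is covered by the sets $\conv\{\pm v_j:j\in J\}$ with $|J|=n$. There are at most $2^k$ of them, and each has volume at most $2^n/n!$. Therefore
\begin{displaymath}
\Pr(\|G\|\leq t)\leq t^n\vol B\leq\left(\frac{2^{\kappa+1}e\,t}{n}\right)^n.
\end{displaymath}
Thus $\|G\|\geq cn$ with probability at least $\frac12$, and $\E\|G\|^\theta\geq c\,n^\theta$. By \eqref{eq_frame}, the measure $\tau:=n^{-1/2}\sum_j\delta_{v_j}$ satisfies the assumption of Theorem \ref{mainthm_zonoid} (i), and $\int\|v\|^\theta d\tau\leq\kappa\sqrt n$.
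\endproof

The upper bound follows from Theorem \ref{thm_naor} and the next lemma, applied to the metric $\|x-y\|^\theta$, because $\ell_2$ embeds isometrically into $L_1$.

\begin{Lemma}
Let $(S,d)$ be a finite metric space and $D\geq1$. Suppose that for each probability measure $\nu$ on $S$ there is a $1$-Lipschitz map $g:S\to\ell_2$ with $\iint|g(x)-g(y)|^2d\nu d\nu\geq D^{-2}\iint d^2\,d\nu d\nu$. Then for each probability measure $\mu$ on $S$ there is a $1$-Lipschitz map $f:S\to\ell_2$ with
\begin{displaymath}
\iint|f(x)-f(y)|\,d\mu d\mu\geq\frac{\Delta}{32D},\quad\text{where }\Delta:=\iint d\,d\mu d\mu.
\end{displaymath}
\end{Lemma}

\proof
We may assume that $\Delta>0$. By compactness, some $1$-Lipschitz map $f$ maximizes the left hand side. Let $b>0$ be the maximum. Choose $x_1$ with $\int|f(x)-f(x_1)|\,d\mu(x)\leq b$. The set $A:=\{x:|f(x)-f(x_1)|\leq2b\}$ has measure at least $\frac12$. Let $\nu$ be the normalized restriction of $\mu$ to $A$.

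Suppose first that $\iint d\,d\nu d\nu\leq\Delta/8$. Choose $x_0$ such that $\varphi:=d(x_0,\cdot)$ satisfies $\int\varphi\,d\nu\leq\Delta/8$. The triangle inequality gives $\int\varphi\,d\mu\geq\Delta/2$. Since $\varphi$ is $1$-Lipschitz, $b\geq\mu(A)(\int\varphi\,d\mu-\int\varphi\,d\nu)\geq3\Delta/16$.

Otherwise, let $g$ be the map associated with $\nu$. The maps $\sqrt{1-t}\,f\oplus\sqrt t\,g$ are $1$-Lipschitz for $0\leq t\leq1$, so the right derivative of their average distance at $t=0$ is non-positive. This means that
\begin{displaymath}
\iint\frac{|g(x)-g(y)|^2}{|f(x)-f(y)|}\,d\mu d\mu\leq b,
\end{displaymath}
with the convention $0/0=0$. On $A\times A$ the denominator is at most $4b$. Hence $4b^2\geq\mu(A)^2D^{-2}(\Delta/8)^2$, which gives $b\geq\Delta/(32D)$.
\endproof

\section{Proof of Theorem \ref{mainthm_lattice}} \label{sec_lattice}

We attach to each large coordinate of a Gaussian vector $u$ a label, which encodes an independent random preimage of $u$ under $Q$. A single label determines a typical $u$ approximately, and this will make certain steps short in the norm. On the other hand, a label is lost when its coordinate becomes small, and this will imply a Poincar\'e inequality for the same steps.

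Let $r$ be a sufficiently large integer. We apply Lemma \ref{lemma_frame} in dimension $r$ and obtain $k=\kappa r$, vectors $v_j$ and a map $Q:\R^k\to\R^r$. Put
\begin{displaymath}
m:=\lceil r^{1/5}\rceil,\quad s:=\left\lceil\frac{k\log m}{m}\right\rceil,\quad\delta:=m^{-1/2},\quad\varepsilon:=\frac1r,
\end{displaymath}
and fix a prime $p$ with $14r/\delta<p\leq30r/\delta$. A vector in $\F_p^k$ will be called {\it sparse} if it has at most $s$ non-zero entries. We compress labels by random linear forms with few terms, a device known from \cite{kor}.

\begin{Lemma} \label{lemma_forms}
There is a list $\mathcal H$ of $M:=\lceil2mk\log p\rceil$ linear forms on $\F_p^k$, each with at most $m$ non-zero coefficients, such that at most $4M/m$ of them vanish on any given vector which is not sparse.
\end{Lemma}

\proof
Take independent forms $h(w)=\sum_{l=1}^ma_lw_{j_l}$ with independent uniform indices $j_l$ and coefficients $a_l\in\F_p$. If $w$ is not sparse, then $\Pr(h(w)=0)\leq(1-s/k)^m+1/p\leq2/m$. By Chernoff's inequality, the assertion fails for $w$ with probability at most $\exp(-2M/(3m))<p^{-k}$.
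\endproof

Let $\mathbb T:=\R^k/(p\delta\Z^k)$ and define
\begin{displaymath}
\ell:\mathbb T\to\F_p^k,\quad\ell(t):=\big(\lfloor t_j/\delta\rfloor\bmod p\big)_{j=1}^k.
\end{displaymath}
Since $\ker Q$ is spanned by integer vectors, its image $\Gamma$ in $\mathbb T$ is a compact subgroup. Each $v_j$ occurs twice, so no coordinate vanishes identically on $\ker Q$. Hence each coordinate of a Haar distributed element of $\Gamma$ is uniform on $\R/p\delta\Z$.

A {\it state} is a pair $(y,z)$ with $y\in\R^k$ and $z=(z_1,\ldots,z_r)\in\Gamma^r$. Its {\it position} is $u:=Qy$, and its {\it $i$-th label} is $\ell(y+z_i)$. In a random state, $y$ is the image of a standard Gaussian vector $G\in\R^r$ under a fixed linear right inverse of $Q$, and $z$ is independent and Haar distributed. In this section, $\E$ and $\Var$ refer to a random state, and $\E_z$ is the expectation over $z$ alone.

\begin{Lemma} \label{lemma_typical}
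There is a closed set $U\subset\R^r$ with $\Pr(G+B_2^r\subset U)\geq1-1/r$ and the following property. If two states have positions $u,u'\in U$, and the difference of their $i$-th labels is sparse for some $i$, then
\begin{displaymath}
|u-u'|^2\leq\frac{Cr\log^2r}{m}.
\end{displaymath}
\end{Lemma}

\proof
Let $\mathcal D$ be the set of vectors of length at most $7\sqrt r$ which have the form $\delta Qa$, where $a\in\Z^k$ is sparse modulo $p$. If $a\equiv a'$ modulo $p$, then $\delta Q(a-a')\in p\delta r^{-1/2}\Z^r$, and $p\delta r^{-1/2}>14\sqrt r$. So each residue class contributes at most one vector, and $|\mathcal D|\leq(kp)^s$. Put
\begin{displaymath}
U:=\left\{u:|u|\leq3\sqrt r,\ |\langle u,d\rangle|\leq R|d|\text{ for all }d\in\mathcal D\right\},\quad R:=C\sqrt{s\log r}.
\end{displaymath}
For a large constant $C$, the probability estimate follows from Gaussian tail bounds and a union bound.

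Now take states $(y,z)$ and $(y',z')$ as in the statement and lift $z_i,z_i'$ to $\ker Q$. Then $(y+z_i)-(y'+z_i')\in\delta a+\delta[-1,1]^k$ for some $a\in\Z^k$ which is sparse modulo $p$. By \eqref{eq_zonotope}, $u-u'=d+e$ with $d=\delta Qa$ and $|e|\leq2\kappa\delta\sqrt r\leq\sqrt r$. In particular, $d\in\mathcal D$. Therefore $|d|^2=\langle u-u'-e,d\rangle\leq(2R+|e|)|d|$, and $|u-u'|\leq2R+4\kappa\delta\sqrt r$.
\endproof

Fix a non-decreasing function $\psi:\R\to[0,1]$ with finitely many values, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$, such that $|\psi(a)-\psi(b)|\leq|a-b|+\varepsilon/\sqrt r$. With a state of position $u$ we associate two vectors, indexed by $(i,h,a)\in\{1,\ldots,r\}\times\mathcal H\times\F_p$:
\begin{align*}
\Phi(y,z)_{i,h,a} & :=\psi(u_i)\,\one\{h(\ell(y+z_i))=a\},\\
w(y,z)_{i,h,a} & :=\frac{1}{rM}\,\one\{u_i\geq5\}\,\one\{h(\ell(y+z_i))=a\}.
\end{align*}
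Both maps have finite range. Define
\begin{equation} \label{eq_norm}
\|x\|:=\max_{(y,z):\,Qy\in U}\ \sum_{i,h,a}w(y,z)_{i,h,a}\,|x_{i,h,a}|.
\end{equation}
After deleting any coordinates on which all these weights vanish, we have a normed space $X$ with a $1$-unconditional basis, and
\begin{equation} \label{eq_dimension}
\dim X\leq rMp\leq Cr^{33/10}\log r.
\end{equation}

Let $(y,z)$ and $(y',z')$ be independent random states. If $u\in U$, then the weight $w(y,z)$ shows that $\|\Phi(y,z)-\Phi(y',z')\|$ is at least the proportion of indices $i$ with $u_i\geq5$ and $u_i'\leq2$. Hence
\begin{equation} \label{eq_spread}
\E\|\Phi(y,z)-\Phi(y',z')\|\geq\Pr(G_1\geq5)\Pr(G_1\leq2)-\frac1r\geq c.
\end{equation}

\begin{Proposition} \label{prop_steps}
There are numbers $L_1,\ldots,L_k$ with $L:=\sum_jL_j\leq Cr^{3/10}\log^2r$ such that for all $\zeta\in[-\varepsilon,\varepsilon]^k$ and $|t|\leq\varepsilon$,
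\begin{displaymath}
\E\|\Phi(y+\zeta+te_j,z)-\Phi(y+\zeta,z)\|\leq\varepsilon L_j.
\end{displaymath}
\end{Proposition}

\proof
Let $\tilde u:=Q(y+\zeta)$, and let $\ell_i,\ell_i'$ be the $i$-th labels of $(y+\zeta,z)$ and $(y+\zeta+te_j,z)$. The difference to be estimated is $x+x'$, where
\begin{align*}
x_{i,h,a} & =\psi((\tilde u+tv_j)_i)\,\big(\one\{h(\ell_i')=a\}-\one\{h(\ell_i)=a\}\big),\\
x'_{i,h,a} & =\big(\psi((\tilde u+tv_j)_i)-\psi(\tilde u_i)\big)\,\one\{h(\ell_i)=a\}.
\end{align*}

Let $\alpha_j$ be the proportion of forms in $\mathcal H$ whose $j$-th coefficient is non-zero. Then $\sum_j\alpha_j\leq m$. The labels $\ell_i,\ell_i'$ can differ only in the $j$-th entry, and they do so with probability at most $\varepsilon/\delta$. The norm of $x$ is at most the proportion of pairs $(i,h)$ with $h(\ell_i)\neq h(\ell_i')$. Thus $\E\|x\|\leq\varepsilon\alpha_j/\delta$.

The entries of $x'$ are bounded by $2\varepsilon/\sqrt r$ and vanish if $\tilde u_i>4$. Take any state with position $u^*\in U$ and labels $\ell_i^*$. Let $\beta_i$ be the proportion of forms with $h(\ell_i)=h(\ell_i^*)$. For $x'$, the sum in \eqref{eq_norm} which belongs to this state is at most
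\begin{displaymath}
\frac{2\varepsilon}{\sqrt r}\,\eta,\quad\text{where }\eta:=\frac1r\sum_{i:\,u_i^*\geq5,\ \tilde u_i\leq4}\beta_i\leq1.
\end{displaymath}
Suppose that $\tilde u\in U$. If none of the vectors $\ell_i-\ell_i^*$ is sparse, then $\eta\leq4/m$ by Lemma \ref{lemma_forms}. If one of them is sparse, then $\eta\leq|\tilde u-u^*|^2/r\leq C(\log^2r)/m$ by Lemma \ref{lemma_typical}. These bounds are uniform in the chosen state. Since $|Q\zeta|\leq1$, the event $\tilde u\notin U$ has probability at most $1/r$. We may therefore take
\begin{displaymath}
L_j:=\frac{\alpha_j}{\delta}+\frac{C\log^2r}{m\sqrt r},
\end{displaymath}
and then $L\leq m^{3/2}+C\sqrt r(\log^2r)/m$.
\endproof

Let us call a Borel function $F:\R^k\times\Gamma^r\to[0,1]$ {\it admissible} if
\begin{enumerate}
\item $F$ is $C^1$ in $y$, and the derivatives $\partial_jF:=\partial F/\partial y_j$ satisfy $|\partial_jF|\leq r^2$;
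\item $F(y+e,z)=F(y,z_1+e,\ldots,z_r+e)$ for all $e\in\ker Q$;
\item $F(y,\cdot)$ does not depend on $z_i$ whenever $(Qy)_i\leq1$.
\end{enumerate}

\begin{Proposition} \label{prop_poincare}
Every admissible function satisfies
\begin{displaymath}
\Var F\leq\frac{C\log r}{\sqrt r}\sum_{j=1}^k\E|\partial_jF|.
\end{displaymath}
\end{Proposition}

\proof
For fixed $y$, let $d_iF:=\E_z[F|z_1,\ldots,z_i]-\E_z[F|z_1,\ldots,z_{i-1}]$. By (ii) and the invariance of Haar measure, $\bar F:=\E_zF$ and $g_i:=\E_z(d_iF)^2$ depend only on $u=Qy$. As functions of $u$ they are $C^1$ with bounded derivatives, and the derivative in direction $v_j$ corresponds to $\partial_j$. We have
\begin{displaymath}
\Var F=\Var\bar F+W,\quad W:=\E(F-\bar F)^2=\sum_{i=1}^r\E g_i.
\end{displaymath}
Since $0\leq\bar F\leq1$, it follows from \eqref{eq_pisier} and \eqref{eq_frame} that
\begin{displaymath}
\Var\bar F\leq\E|\bar F-\E\bar F|\leq\frac{C}{\sqrt r}\sum_j\E|\partial_{v_j}\bar F|\leq\frac{C}{\sqrt r}\sum_j\E|\partial_jF|.
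\end{displaymath}

By (iii), the non-negative function $g_i$ vanishes where $u_i\leq1$. Gaussian integration by parts gives $\E g_i\leq\E[u_ig_i]=\E[\partial g_i/\partial u_i]$. By \eqref{eq_zonotope}, the $i$-th basis vector of $\R^r$ equals $r^{-1/2}\sum_jb_{ij}v_j$ with $|b_{ij}|\leq1$. As $d_i$ is an orthogonal projection in $L_2(\Gamma^r)$ which commutes with $\partial_j$, we have $\partial_{v_j}g_i=2\E_z[\partial_jF\cdot d_iF]$. Summing over $i$ yields
\begin{equation} \label{eq_transform}
W\leq\frac{2}{\sqrt r}\sum_{j=1}^k\E[\partial_jF\cdot T_j],\quad T_j:=\sum_{i=1}^rb_{ij}\,d_iF.
\end{equation}

Let $q:=3\log r$ and $\lambda:=eq$. We apply \eqref{eq_burkholder} for each fixed $y$ and use $|F-\bar F|\leq1$ to get $\E|T_j|^q\leq q^qW$. Consequently,
\begin{displaymath}
\E\big[|T_j|\,\one\{|T_j|>\lambda\}\big]\leq\lambda^{1-q}q^qW=\lambda r^{-3}W.
\end{displaymath}
Splitting the expectations in \eqref{eq_transform} at $|T_j|=\lambda$ and using (i), we find
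\begin{displaymath}
W\leq\frac{2\lambda}{\sqrt r}\sum_j\E|\partial_jF|+\frac{2\kappa\lambda}{\sqrt r}\,W.
\end{displaymath}
For large $r$, the last term is at most $W/2$.
\endproof

\proof[Proof of Theorem \ref{mainthm_lattice}]
Let $D>\av(X)$. We apply Definition \ref{def_av} to the range of $\Phi$, equipped with the law of $\Phi$ at a random state, and decompose the resulting map as in \eqref{eq_cuts}. The functions $F_A:=\one_A\circ\Phi$ take values in $\{0,1\}$, so \eqref{eq_spread} gives
\begin{equation} \label{eq_variance}
2\sum_A\lambda_A\Var F_A\geq c.
\end{equation}

Let $\rho$ be a smooth probability density supported in $[-\varepsilon,\varepsilon]$ with $\int|\rho'|\leq C/\varepsilon$. Let $\zeta\in\R^k$ have independent coordinates with density $\rho$, and put $\tilde F_A(y,z):=\E_\zeta F_A(y+\zeta,z)$. If $\zeta^j$ denotes $\zeta$ with its $j$-th coordinate replaced by $0$, then
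\begin{displaymath}
\partial_j\tilde F_A(y,z)=-\int\rho'(t)\,\E_\zeta\left[F_A(y+\zeta^j+te_j,z)-F_A(y+\zeta^j,z)\right]dt.
\end{displaymath}
The function $\tilde F_A$ is admissible. Indeed, (i) follows from this formula and (ii) is inherited from $\Phi$. Condition (iii) holds because $|Q\zeta|\leq1$ and $\psi$ vanishes on $(-\infty,2]$.

The same formula and Proposition \ref{prop_steps} imply that $\sum_A\lambda_A\E|\partial_j\tilde F_A|\leq CDL_j$. Passing from $y$ to $y+\zeta$ one coordinate at a time, we also get $\sum_A\lambda_A\E|F_A-\tilde F_A|\leq D\varepsilon L$. Since $\Var F_A\leq2\Var\tilde F_A+2\E|F_A-\tilde F_A|$, Proposition \ref{prop_poincare} and \eqref{eq_variance} show that
\begin{displaymath}
c\leq CDL\left(\frac{\log r}{\sqrt r}+\varepsilon\right).
\end{displaymath}
Hence $\av(X)\geq c\,r^{1/5}/\log^3r$.

Given a large $n$, take $r:=\lfloor n^{3/10}\rfloor$. Then $\dim X\leq n$ by \eqref{eq_dimension}. The space $X\oplus_1\ell_1^{n-\dim X}$ has a $1$-unconditional basis, and its average distortion is at least $c\,n^{3/50}/\log^3n\geq c'n^{1/17}$. The remaining values of $n$ are covered by the trivial bound $\av\geq1$.
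\endproof

Remark: Theorem \ref{mainthm_zonoid} cannot give such a bound. Let $X$ be $n$-dimensional, $n\geq2$, with a $1$-unconditional basis. Let $G$ and $\tau$ be as in Theorem \ref{mainthm_zonoid} (i) for some Euclidean structure on a subspace of $X$, and let $a_i$ be the standard deviation of the $i$-th coordinate of $G$ in the unconditional basis. Then $\E\|G\|\leq C\sqrt{\log n}\,\|(a_i)\|$. The assumption on $\tau$, applied to the coordinate functionals, gives $\|(a_i)\|\leq\int\|v\|\,d\tau(v)$.

\section{Conductance and Schatten norms}

\proof[Proof of Corollary \ref{cor_conductance}]
We use the usual duality between cuts and embeddings \cite{llr,naor14}. By Theorem \ref{mainthm_sharp}, there are points $x_i$ in an $n$-dimensional normed space and a probability vector $(\pi_i)$ such that $\Delta:=\sum\pi_i\pi_j\|x_i-x_j\|>0$ and every $1$-Lipschitz map of these points into $L_1$ has average distance less than $\Delta/D$, where $D=c\sqrt n$. By continuity, we may assume that all $\pi_i$ are positive.

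In view of \eqref{eq_cuts}, maximizing the average distance is a linear program in the variables $\lambda_A$. Its dual provides symmetric weights $b_{ij}\geq0$, $i\neq j$, with
\begin{displaymath}
\sum_{i\neq j}b_{ij}\|x_i-x_j\|<\frac{\Delta}{D},\qquad\sum_{i\in A,j\notin A}b_{ij}\geq\pi(A)(1-\pi(A))\quad\text{for all }A.
\end{displaymath}
For small $t>0$, put $a_{ij}:=tb_{ij}/\pi_i$ for $i\neq j$ and choose the diagonal so that the matrix is stochastic. It is reversible and has conductance $h\geq t/2$. Therefore $\sum\pi_ia_{ij}\|x_i-x_j\|<2h\Delta/D$, and \eqref{eq_cheeger} forces $K\geq D/(2h)$.
\endproof

\proof[Proof of Corollary \ref{cor_schatten}]
The upper bound is the distortion of the identity map into the Euclidean space $S_2^m$.

Let $a,b$ be independent and uniform in $\{\pm m^{-1/2}\}^m$. All Schatten norms of $v:=ab^T$ are equal to $1$. Khintchine's inequality in $b$, Jensen's inequality, and Khintchine's inequality in $a$ give
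\begin{displaymath}
\E|\langle\xi,v\rangle|\geq\frac{\E|\xi^Ta|}{\sqrt{2m}}\geq\frac{1}{\sqrt{2m}}\Big(\sum_j\big(\E|(\xi^Ta)_j|\big)^2\Big)^{\frac12}\geq\frac{|\xi|}{2m}.
\end{displaymath}
We can thus take $\tau$ in Theorem \ref{mainthm_zonoid} (i) to be $2m$ times the law of $v$, and obtain $\av(S_p^m)\geq\E\|G\|_{S_p}/(16m)$ for a standard Gaussian matrix $G$.

From $|G|^2\leq\|G\|_{S_1}\|G\|_{S_\infty}$ we deduce $cm^2\leq(\E|G|)^2\leq\E\|G\|_{S_1}\E\|G\|_{S_\infty}$. Since $\E\|G\|_{S_\infty}\leq2\sqrt m$, it follows that
\begin{displaymath}
\E\|G\|_{S_p}\geq m^{\frac1p-1}\,\E\|G\|_{S_1}\geq c\,m^{\frac1p+\frac12}.
\end{displaymath}
\endproof

\end{document}
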